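\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ov}{\overline}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[The P\'olya--Valiron inequality]
{The order of the best constant in the P\'olya--Valiron inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 30D20, 30D15; Secondary 30E20, 31A15}
\keywords{Entire functions, maximum modulus, zeros, canonical products,
logarithmic potential, Cauchy transform, Menger curvature}

\begin{abstract}
Let $f(z)$ be an entire function of non-integral order $\rho>1$, with maximum
modulus $M(r,f)$ and with $n(r)$ zeros in $|z|\le r$. We prove that the best
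constant $K_\rho$ in the inequality
$\liminf_{r\to\infty}\log M(r,f)/n(r)\le K_\rho$ is comparable to
$|\sin\pi\rho|^{-1}+\sqrt{\log\rho}$. This improves both classical bounds of
P\'olya and Valiron, and settles the question on the order of magnitude of
$K_\rho$ raised by Shea and Wainger. We also show that their conjecture
$K_\rho=\pi/|\sin\pi\rho|$ fails for every non-integral $\rho>1$.
\end{abstract}

\maketitle

\section{Introduction}

Let $f(z)$ be an entire function of finite order $\rho$. Denote by $n(r)$ the
number of its zeros in $|z|\le r$, counted with multiplicities, and set
$$ M(r,f):=\max_{|z|=r}|f(z)|. $$
By Jensen's formula, a function with many zeros has to grow fast. If $\rho$ is
not an integer, then the zeros also limit the growth, in the sense that
\begin{equation} \label{1.1}
\liminf_{r\to\infty}\frac{\log M(r,f)}{n(r)}\le K
\end{equation}
with $K$ depending only on $\rho$. The problem is to determine the smallest
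constant $K_\rho$ for which (\ref{1.1}) holds for {\it all} entire functions of
order $\rho$.

The case $0<\rho<1$ was settled by Valiron \cite{Va} and P\'olya \cite{Po}, who
found that $K_\rho=\pi/\sin\pi\rho$. For $\rho>1$, their work gives
\begin{equation} \label{1.2}
\frac{\pi}{|\sin\pi\rho|}\le K_\rho\le
\frac{\pi}{|\sin\pi\rho|}+A_0(1+\log\rho),
\end{equation}
where $A_0$ is an absolute constant (see the account in \cite{SW}, where
$1/K_\rho$ is denoted by $C(\rho)$). The lower bound comes from the Lindel\"of
functions, which are the canonical products with zeros $-k^{1/\rho}$,
$k=1,2,\ldots$. The logarithm in the upper bound appears when every zero is
given the argument that makes its contribution at a fixed point as large as
possible. It is not clear how much of this logarithm is real, because the same
zeros have to serve for all large circles.

Shea and Wainger \cite{SW} used singular integrals to remove the logarithm for
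functions with zeros on a ray. They conjectured that the Lindel\"of functions
are extremal in general, that is,
\begin{equation} \label{1.3}
K_\rho=\frac{\pi}{|\sin\pi\rho|},\quad \rho>1,
\end{equation}
and pointed out that even the order of magnitude of $K_\rho$ for large $\rho$
was unknown. In the related problem for the Nevanlinna characteristic, the
Lindel\"of functions are indeed extremal up to an absolute factor, as was shown
by Miles and Shea \cite{MS}. We refer to \cite{Mi} for the case of zeros with
infinite exponent of convergence. We know of no improvement in the order of
either bound in (\ref{1.2}) for unrestricted zeros.

We find the order of magnitude of $K_\rho$, uniformly over all non-integral
$\rho>1$. Neither side of (\ref{1.2}) gives the answer: the correct additional
term is $\sqrt{\log\rho}$. We then show that (\ref{1.3}) is false for each such
$\rho$, and treat the same problem for the integrated counting function.

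\section{Results}

The order $\rho>1$ is assumed to be non-integral throughout. We write
$X\asymp Y$ if $X/Y$ lies between two positive absolute constants.

\begin{thm} \label{thm1}
There are absolute constants $a,A>0$ such that
\begin{equation} \label{2.1}
a\sqrt{\log\rho}\le K_\rho\le\frac{\pi}{|\sin\pi\rho|}+A\sqrt{1+\log\rho}.
\end{equation}
\end{thm}

Together with the Lindel\"of functions, this gives matching bounds.

\begin{cor} \label{cor1}
We have
\begin{equation} \label{2.2}
K_\rho\asymp\frac{1}{|\sin\pi\rho|}+\sqrt{\log\rho}.
\end{equation}
\end{cor}

For example, (\ref{1.3}) predicts that $K_{q+1/2}=\pi$ for all integers
$q\ge1$, while in fact $K_{q+1/2}$ grows like $\sqrt{\log q}$. On the other
hand, (\ref{2.1}) shows that (\ref{1.3}) is asymptotically correct when
$|\sin\pi\rho|\sqrt{1+\log\rho}\to0$.

The proof of the upper bound starts from the device used by Boyd \cite{Bo} and
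Pritsker \cite{Pr} to estimate a factor of a polynomial. The logarithm of the
distance to each zero is raised to $\log\max(|s|,\delta)$. This is the potential
of the uniform measure on a circle, so that the value at a point is dominated by
a circular mean of the whole product. In \cite{Pr}, that mean is estimated by
the Bernstein--Walsh lemma. We apply the device in logarithmic coordinates, with
$\delta=1/\rho$, and differentiate the mean. The derivative of
$\log\max(|s|,\delta)$ is the Cauchy kernel truncated at $\delta$. Thus we arrive
at an odd singular integral that involves only about $\log\rho$ scales.

A gain of the square root in this situation was discovered by Anderson and
Eiderman \cite{AE}, in their solution of the Macintyre--Fuchs problem on the
logarithmic derivative of a polynomial. It rests on the symmetrization of
Melnikov \cite{Me} and Melnikov--Verdera \cite{MV}. Our Lemma \ref{lem1} is a
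variant of the estimates in \cite{AE} and \cite{ENV}, and we give a direct
proof of it.

For the lower bound, we place the zeros near copies of the four corner Cantor
set (cf. \cite{Ga}). Sets of this kind also provide the examples in \cite{AE}.
The Cauchy transform of such a set is large only at {\it most} of its points,
whereas we need a large value of $|f|$ on {\it every} large circle. We overcome
this by adding a second copy of the set, whose charges are given by the
conjugate Cauchy transform of the first. Melnikov's identity then shows that the
two transforms are never small simultaneously.

Theorem \ref{thm1} contradicts (\ref{1.3}) only for large orders. A much simpler
example covers all orders, although it does not affect the order of magnitude.

\begin{thm} \label{thm2}
For every non-integral $\rho>1$, we have $K_\rho>\pi/|\sin\pi\rho|$.
\end{thm}

Here it is enough to bend the ray of zeros of the Lindel\"of function into a
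logarithmic spiral. The asymptotic behavior of products with zeros on spirals is
well known (cf. \cite{Ba}), and we include the short computation that is needed.

Finally, let
$$ N(r):=\int_0^r\frac{n(t)-n(0)}{t}\,dt+n(0)\log r, $$
and let $K^*_\rho$ be the best constant in (\ref{1.1}) when $n(r)$ is replaced by
$N(r)$.

\begin{thm} \label{thm3}
We have
\begin{equation} \label{2.3}
K^*_\rho\asymp\rho\left(\frac{1}{|\sin\pi\rho|}+\sqrt{\log\rho}\right).
\end{equation}
\end{thm}

The exact values of $K_\rho$ and $K_\rho^*$ for $\rho>1$ remain unknown.

\section{Proofs}

The letters $C$ and $c$ stand for positive absolute constants, which may change
from line to line. Constants in $O(\cdot)$ are absolute, unless stated
otherwise. Set
$$ q:=[\rho],\quad \gamma:=\rho-q,\quad \kappa:=\frac{\pi}{|\sin\pi\rho|}, $$
and note that $\kappa\ge\pi$ and $1/\gamma+1/(1-\gamma)\le\kappa+2$. Consider the
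primary factor $E(w):=(1-w)\exp(w+\cdots+w^q/q)$, and define the
$2\pi i$-periodic functions
$$ \Lambda(s):=\log|E(e^s)|,\qquad h(s):=\frac{e^s}{e^s-1}. $$
The logarithmic derivative of $E(e^s)$ is $e^{qs}h(s)$. Hence
\begin{equation} \label{3.1}
\Lambda(s)=\re\int_\Gamma e^{qt}h(t)\,dt,
\end{equation}
where $\Gamma$ is any polygonal path that comes from $\re t=-\infty$, avoids
$2\pi i\Z$ and ends at $s$.

We use two classical facts (see \cite[Ch. I]{Le}). An entire function of
non-integral order $\rho$ has the form $z^me^{P(z)}\prod_kE(z/a_k)$ with
$\deg P\le q$, and its counting function $n(r)$ has order $\rho$. Conversely, if
the counting function of $\{a_k\}$ has order $\rho$, then $\prod_kE(z/a_k)$ is an
entire function of order $\rho$.

We need three lemmas. The first one serves for the upper bound in (\ref{2.1}),
and the other two for the lower bound. For $0<\delta\le1$, let
\begin{equation} \label{3.2}
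k(s):=\frac{\ov s\,\max(1-|s|,0)}{\max(|s|,\delta)^2},\quad s\in\C.
\end{equation}
Given a complex measure $\nu$ in $\C$, we define for $x\in\R$
$$ m_\nu(x):=\frac1\delta\,|\nu|\big(\{z:|\re z-x|\le\delta\}\big),\qquad
\Phi_\nu(x):=\sup_{y\in\R}|(k*\nu)(x+iy)|. $$

\begin{lem} \label{lem1}
If $\nu$ is finite and has compact support, then
$$ \|\Phi_\nu\|_{L^3(\R)}\le C\sqrt{\log(4/\delta)}\ \|m_\nu\|_{L^3(\R)}. $$
\end{lem}

\begin{proof}
Put $L:=\log(4/\delta)$. We first show that every finite positive measure
$\sigma$ with compact support satisfies
\begin{equation} \label{3.3}
\int|k*\sigma|^2\,d\sigma\le CL\,\|m_\sigma\|_3^3.
\end{equation}
The kernel $k$ is odd, vanishes for $|s|\ge1$, and
$$ |k(s)|\le\frac{2}{\delta+|s|},\qquad
|k(s)-k(s')|\le\frac{C|s-s'|}{(\delta+\min(|s|,|s'|))^2}. $$
The left hand side of (\ref{3.3}) is the integral of
$\re\big(k(z_1-z_2)\ov{k(z_1-z_3)}\big)$ with respect to
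$\sigma\times\sigma\times\sigma$. It is therefore one third of the integral of
the symmetric function $p(z_1,z_2,z_3)$ obtained by adding the three cyclic
permutations of this expression. Since $k$ is odd,
$$ p=\re\Big(k(z_1-z_2)\ov{\big(k(z_1-z_3)-k(z_2-z_3)\big)}\Big)
+\re\Big(k(z_3-z_1)\ov{k(z_3-z_2)}\Big). $$
Let $D$ be the diameter of the triple. We may label the points so that
$|z_1-z_2|$ is the shortest side, and then the other two sides are at least
$D/2$. It follows that $|p|\le C(\delta+D)^{-2}$. Also, $p=0$ for $D>2$. Thus
$|p|\le C\int_\delta^4\mathbf 1_{\{D\le t\}}\,t^{-3}dt$, and
\begin{equation} \label{3.4}
\int|k*\sigma|^2\,d\sigma\le
C\int_\delta^4\int\sigma\big(\{w:|w-z|\le t\}\big)^2\,d\sigma(z)\,\frac{dt}{t^3}.
\end{equation}
If $t\ge\delta$ and $|x-\re z|\le\delta$, then
$$ \sigma\big(\{w:|w-z|\le t\}\big)\le
\psi_t(x):=\frac12\int_{x-3t}^{x+3t}m_\sigma(\xi)\,d\xi, $$
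and $\|\psi_t\|_3\le3t\|m_\sigma\|_3$. Averaging over such $x$ and using
H\"older's inequality, we see that the inner integral in (\ref{3.4}) is at most
$\frac12\int\psi_t^2m_\sigma\,dx\le\frac92t^2\|m_\sigma\|_3^3$. This proves
(\ref{3.3}).

By splitting $\nu$ into four positive measures dominated by $|\nu|$, we may
assume that $\nu\ge0$. The function $k*\nu$ is continuous and has compact
support, so that $\|\Phi_\nu\|_3<\infty$. Choose a Borel function $y(x)$, with
rational values, such that $|(k*\nu)(x+iy(x))|\ge\Phi_\nu(x)/2$. For
$\theta>0$, let $\tau$ be the image of the measure $\theta\Phi_\nu(x)\,dx$ under
the map $x\mapsto x+iy(x)$. Then $\|m_\tau\|_3\le2\theta\|\Phi_\nu\|_3$. Applying
(\ref{3.3}) to $\nu+\tau$ and to $\tau$, we obtain
\begin{align*}
\frac\theta4\|\Phi_\nu\|_3^3\le\int|k*\nu|^2d\tau
&\le2\int|k*(\nu+\tau)|^2d(\nu+\tau)+2\int|k*\tau|^2d\tau\\
&\le C_1L\left(\|m_\nu\|_3^3+\theta^3\|\Phi_\nu\|_3^3\right),
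\end{align*}
with an absolute constant $C_1$. The choice $\theta=(8C_1L)^{-1/2}$ completes the
proof.
\end{proof}

We next describe the Cantor set. Let $J\ge1$ and $Q:=4^J$. Write each integer
$0\le j<Q$ in base $4$ as
$j=\sum_{n=1}^J(2\varepsilon_n+\varepsilon_n')4^{J-n}$, where
$\varepsilon_n,\varepsilon'_n\in\{0,1\}$, and put
$$ z_j:=(2-i)\sum_{n=1}^J4^{-n}(\varepsilon_n+i\varepsilon_n'). $$
Then $\re z_j=j/Q$ and $-1/3\le\im z_j\le2/3$. For $l\ne j$, let $n(j,l)$ be the
position of the first digit in which $j$ and $l$ differ. Given $j$ and $n$, there
are $3Q4^{-n}$ indices $l$ with $n(j,l)=n$, and they satisfy
\begin{equation} \label{3.5}
4^{-n}\le|z_j-z_l|\le5\cdot4^{-n}.
\end{equation}
Since $0\le\re(z_j/(2-i))\le1/3$ and $\re(1/(2-i))=2/5$, we also have, for all
$j$ and $l$,
\begin{equation} \label{3.6}
|z_j-z_l-p|\ge\sqrt5/15>1/7,\quad p\in\Z\setminus\{0\}.
\end{equation}
Define
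$$ S_j:=\frac1Q\sum_{l\ne j}\frac{1}{z_j-z_l},\qquad
T_j:=\frac1Q\sum_{l\ne j}\frac{\ov{S_l}}{z_j-z_l}. $$

\begin{lem} \label{lem2}
For all $j$ and all $l\ne j$, we have
\begin{gather}
|S_j|\le3J,\qquad |S_j-S_l|\le C\,(J-n(j,l)+1), \label{3.7}\\
|S_j|^2+2|T_j|\ge cJ. \label{3.8}
\end{gather}
Furthermore,
\begin{equation} \label{3.9}
\frac1Q\sum_j|S_j|^2\le CJ.
\end{equation}
\end{lem}

\begin{proof}
By (\ref{3.5}), the indices $m$ with a given value of $n(j,m)$ contribute at most
$3$ to $|S_j|$. This gives the first bound in (\ref{3.7}). Let $n=n(j,l)$. If
$n(j,m)=n'<n$, then $n(l,m)=n'$ too, and such indices $m$ contribute at most
$\sum_{n'<n}15\cdot4^{n'-n}\le5$ to $|S_j-S_l|$. The remaining terms of each sum
add up to at most $3(J-n+1)$ in absolute value. Hence (\ref{3.7}) holds.

Consider a triangle with sides $a_1,a_2,a_3$, opposite angles
$\phi_1,\phi_2,\phi_3$ and circumradius $R$, where $R=\infty$ for collinear
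vertices. Melnikov's identity \cite{Me} states that
$$ \frac{\cos\phi_1}{a_2a_3}+\frac{\cos\phi_2}{a_1a_3}+\frac{\cos\phi_3}{a_1a_2}
=\frac1{2R^2}. $$
We have
$$ |S_j|^2=\frac1{Q^2}\sum_{l\ne j}\sum_{m\ne j}
\frac{1}{(z_j-z_l)\ov{(z_j-z_m)}},\qquad
-T_j=\frac1{Q^2}\sum_{l\ne j}\sum_{m\ne l}
\frac{1}{(z_l-z_j)\ov{(z_l-z_m)}}. $$
On taking real parts and symmetrizing the second sum in $l$ and $m$, we find that
\begin{equation} \label{3.10}
|S_j|^2-2\re T_j=\frac{3}{Q^2}\sum_{l\ne j}\frac1{|z_j-z_l|^2}
+\frac1{2Q^2}\sum_{l,m}\frac1{R(z_j,z_l,z_m)^2},
\end{equation}
where the last sum is over the ordered pairs with $j,l,m$ distinct.

For each $n$, there are $6(Q4^{-n})^2$ pairs such that $j,l,m$ have the same
first $n-1$ digits and three different $n$-th digits. A similarity with ratio
$4^n/\sqrt5$ takes the corresponding points into the squares $[0,\frac13]^2$,
$[1,\frac43]\times[0,\frac13]$ and $[0,\frac13]\times[1,\frac43]$, one point in
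each. The resulting triangle has sides less than $2$ and area at least
$\frac12(\frac49-\frac19)=\frac16$, so that its circumradius is at most $12$.
Thus $R(z_j,z_l,z_m)\le27\cdot4^{-n}$ for these pairs. Summing over $n$ in
(\ref{3.10}), we obtain (\ref{3.8}).

In the opposite direction, there are at most $(4Q4^{-n})^2$ pairs with
$\min(n(j,l),n(j,m))=n$, and $R\ge4^{-n}/2$ for each of them. The first term on
the right of (\ref{3.10}) is bounded, by (\ref{3.5}). Hence the right hand side
of (\ref{3.10}) is at most $CJ$. Since $\sum_jT_j=-\sum_j|S_j|^2$, summation over
$j$ gives (\ref{3.9}).
\end{proof}

\begin{lem} \label{lem3}
Suppose that $|\im s|\le\pi$ and $d:=\min(|s|,1)\ge1/q$. Put
$\mu:=e^{q\re s}\min(1,e^{\re s})$. Then
\begin{equation} \label{3.11}
\left|q\Lambda(s)-\re\big(e^{qs}h(s)\big)\right|\le\frac{C\mu}{qd^2}
\qquad\text{and}\qquad |q\Lambda(s)|\le\frac{C\mu}{d}.
\end{equation}
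\end{lem}

\begin{proof}
If $\re s\le0$ or $|\im s|\ge d/2$, we take a horizontal ray as the path
$\Gamma$ in (\ref{3.1}). Otherwise $\re s>d/2$, and we take the horizontal ray
ending at $\re s+id/2$, followed by a vertical segment. In either case $\Gamma$
lies in $\{\re t\le\re s\}$, at distance at least $d/2$ from $2\pi i\Z$.
Therefore
$$ |h^{(m)}(t)|\le Cd^{-1-m}\min(1,e^{\re s}),\quad t\in\Gamma,\ m=0,1,2. $$
Moreover, $\int_\Gamma|e^{qt}|\,|dt|\le(1/q+d)e^{q\re s}\le2de^{q\re s}$. Both
estimates now follow from the identity
$$ q\int_\Gamma e^{qt}h(t)\,dt=e^{qs}h(s)-\frac1qe^{qs}h'(s)
+\frac1q\int_\Gamma e^{qt}h''(t)\,dt, $$
which is obtained by integrating by parts twice.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
{\it The upper bound.} Let $f(z)=z^me^{P(z)}\Pi(z)$ be of order $\rho$, where
$\Pi(z)=\prod_kE(z/a_k)$. Discarding the zero at the origin only decreases
$n(r)$, so that we may let $n(r)$ count the points $a_k$. Set $\delta:=1/\rho$
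and $L:=\log(4\rho)$. We use the representation
\begin{equation} \label{3.12}
\log\max(|s|,\delta)=\frac1{2\pi}\int_0^{2\pi}\log|s+\delta e^{i\theta}|\,d\theta.
\end{equation}
Let $\Lambda_\delta(s)$ be the mean of $\Lambda$ over the circle of radius
$\delta$ about $s$. Since $\Lambda(s)-\log|s|$ is harmonic for $|\im s|<2\pi$, it
follows from (\ref{3.12}) that
$$ \Lambda(s)\le\Lambda_\delta(s)=\Lambda(s)-\log|s|+\log\max(|s|,\delta),
\quad|\im s|\le\pi. $$
Differentiating $\Lambda_\delta$ in the horizontal direction, we conclude that
\begin{equation} \label{3.13}
\Lambda(s)\le\int_{-\infty}^0\re F(s+t)\,dt,\qquad
F(s):=e^{qs}h(s)-\frac1s\,\mathbf 1_{\{|s|<\delta\}},
\end{equation}
for $|\im s|\le\pi$. Write $F(s)=e^{\rho\re s+iq\im s}G(s)$. If $|s|<\delta$,
then $|G(s)|\le C\rho$. If $|s|\ge\delta$, then $G(s)=e^{-\gamma\re s}h(s)$,
which is $1/s+O(1)$ for $|s|\le1$. Comparing with the kernel (\ref{3.2}), we
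obtain
\begin{equation} \label{3.14}
|G(s)-k(s)|\le V(\re s),\quad|\im s|\le\pi,
\end{equation}
where
$$ V(t):=C\rho\,\mathbf 1_{\{|t|\le\delta\}}+Ce^{-|t|}
+\min\big(e^{-\gamma t},e^{(1-\gamma)t}\big). $$
Note that $\int_\R V(t)\,dt\le\kappa+C$.

Introduce the measures
$$ \nu_0:=\sum_k|a_k|^{-\rho}\,\delta_{\log|a_k|}\quad\text{on }\R,\qquad
\nu:=\sum_\alpha e^{-\rho\re\alpha-iq\im\alpha}\,\delta_\alpha\quad\text{on }\C, $$
where $\delta_\alpha$ is the unit mass at $\alpha$, and $\alpha$ runs over those
logarithms of the $a_k$ for which $|\im\alpha|\le\pi+1$. Each $a_k$ occurs at
most twice in $\nu$. Let $\zeta=x+iy$ with $|y|\le\pi$, and choose the logarithms
$\alpha_k$ of $a_k$ so that $|\im(\zeta-\alpha_k)|\le\pi$. As the kernel
(\ref{3.2}) vanishes outside the unit disk, (\ref{3.14}) gives
$$ e^{-\rho x}\Big|\sum_kF(\zeta-\alpha_k)\Big|\le\Phi_\nu(x)+(V*\nu_0)(x). $$
We apply (\ref{3.13}) to each term of
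$\log|\Pi(e^\zeta)|=\sum_k\Lambda(\zeta-\alpha_k)$. The sum and the integral may
be interchanged, because $F(s)e^{-(q+1)s}$ is bounded and
$\sum_k|a_k|^{-q-1}<\infty$. With the notation
$$ e_\rho(t):=e^{-\rho t}\mathbf 1_{\{t\ge0\}},\qquad
g(x):=(e_\rho*\nu_0)(x)=e^{-\rho x}n(e^x), $$
the result is
\begin{equation} \label{3.15}
e^{-\rho x}\log M(e^x,\Pi)\le H(x):=(e_\rho*\Phi_\nu)(x)+(V*g)(x).
\end{equation}

Observe that
$m_\nu(x)\le2\rho\,\nu_0([x-\delta,x+\delta])\le2e^2\rho\,g(x+\delta)$. For
$j\in\Z$, the values of $\Phi_\nu$ on $[j,j+1]$ depend only on the restriction of
$\nu$ to the strip $j-1\le\re\alpha\le j+2$. Lemma \ref{lem1}, applied to this
restriction, shows that
\begin{equation} \label{3.16}
\int_j^{j+1}\Phi_\nu^3\,dx\le C\rho^3L^{3/2}\int_{j-2}^{j+4}g^3\,dx.
\end{equation}
Fix $0<\epsilon<\min(\gamma,1-\gamma)$, and consider for $x_0>0$ the norm
$$ \|\phi\|:=\left(\int_\R|\phi(x)|^3e^{-3\epsilon|x-x_0|}\,dx\right)^{1/3}. $$
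Summing (\ref{3.16}) with the corresponding weights, we get
$\|\Phi_\nu\|\le C\rho\sqrt L\,\|g\|$. A translation by $t$ increases this norm
at most $e^{\epsilon|t|}$ times. Hence Minkowski's inequality gives
\begin{equation} \label{3.17}
\|H\|\le B_\epsilon\|g\|,\qquad
B_\epsilon:=C\sqrt L+\int_\R V(t)e^{\epsilon|t|}\,dt.
\end{equation}
Since $n(r)$ has order $\rho$ and vanishes for small $r$, the norm $\|g\|$ is
finite. Also, there are arbitrarily large $x_0$ with
$g(x_0)\ge e^{-\epsilon x_0/2}$, and $g\ge g(x_0)/e$ on $[x_0,x_0+\delta]$. Thus
\begin{equation} \label{3.18}
\limsup_{x_0\to\infty}e^{\epsilon x_0}\|g\|=\infty.
\end{equation}

Suppose now that $\log M(r,f)\ge Kn(r)$ for all $r\ge e^X$, where $K,X>0$. In
this paragraph, the constants in $O(\cdot)$ may depend on everything except $x$
and $x_0$. By (\ref{3.15}),
$$ Kg(x)\le H(x)+O(e^{-\gamma x}),\quad x\ge X. $$
As $e^{-\epsilon|x-x_0|}\le e^{-\epsilon x_0}e^{\epsilon x}$, both the error term
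on $[X,\infty)$ and the restriction of $g$ to $(-\infty,X]$ have norm
$O(e^{-\epsilon x_0})$. It follows from (\ref{3.17}) that
\begin{equation} \label{3.19}
K\|g\|\le B_\epsilon\|g\|+O(e^{-\epsilon x_0}),
\end{equation}
and then $K\le B_\epsilon$ by (\ref{3.18}). Letting $\epsilon\to0$, we obtain
$K\le\kappa+C\sqrt L$, which is the upper bound in (\ref{2.1}).

\medskip
{\it The lower bound.} Let $c_1>0$ be a small absolute constant, to be chosen
below. If $\kappa>c_1\sqrt{\log\rho}$, then the required bound follows from
$K_\rho\ge\kappa$. We therefore assume that
\begin{equation} \label{3.20}
\kappa\le c_1\sqrt{\log\rho}.
\end{equation}
Since $\kappa\ge\pi$, we can make $\rho$ as large as we wish by decreasing $c_1$.
Choose $J$ so that $q/8<Q=4^J\le q/2$. Then $J\asymp\log\rho$ and
$2\le\rho/Q\le16$. Put $\ell:=\log J\ge1$, and define
$$ \beta_{j,0}:=1,\qquad\beta_{j,1}:=\frac{\ov{S_j}}{\sqrt J},\qquad
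w_j:=|\beta_{j,0}|+|\beta_{j,1}|=1+\frac{|S_j|}{\sqrt J}. $$
We extend $w_j$ to all integers with period $Q$. By (\ref{3.7}) and (\ref{3.9}),
\begin{equation} \label{3.21}
1\le w_j\le4\sqrt J,\qquad\sum_{j=0}^{Q-1}w_j\le CQ.
\end{equation}
For integers $p\ge0$, $0\le j<Q$ and $\iota\in\{0,1\}$, let
$$ \alpha=\alpha_{p,j,\iota}:=p+z_j+\pi i\iota+i\theta_{j,\iota}, $$
where $\theta_{j,\iota}\in[-\pi/q,\pi/q]$ is selected so that
\begin{equation} \label{3.22}
|\beta_{j,\iota}|\,e^{-iq\im\alpha}=\beta_{j,\iota}.
\end{equation}
Let $f$ be the canonical product of genus $q$ that has a zero of multiplicity
$\lceil|\beta_{j,\iota}|e^{\rho\re\alpha}\rceil$ at each point $e^\alpha$. Its
zeros lie on the circles $|z|=e^{l/Q}$, $l=0,1,\ldots$, and the number of zeros
on the $l$-th circle is between $w_le^{\rho l/Q}$ and $w_le^{\rho l/Q}+2$. Hence
$f$ has order $\rho$.

Let $v$ be a large integer and $x:=(v+1/2)/Q$. Take any integer $l$ with
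$|l-v|\le\ell$, and write $l=pQ+j$ with $0\le j<Q$. Let $\iota\in\{0,1\}$, and
let $\zeta=x+iy$, where $|y-\im z_j-\pi\iota|\le\pi/q$. We claim that
\begin{equation} \label{3.23}
e^{-\rho x}\log|f(e^\zeta)|=\frac Qq\re\big(e^{iqy}U_{j,\iota}\big)
+O(\kappa+\ell^2w_j)+o(1).
\end{equation}
Here $U_{j,0}:=S_j$, $U_{j,1}:=T_j/\sqrt J$, and $o(1)$ tends to zero as
$v\to\infty$ for fixed $\rho$, uniformly in the other parameters.

All differences $s=\zeta-\alpha$ satisfy $|\re s|\ge1/(2Q)\ge1/q$, so that Lemma
\ref{lem3} applies to them, after reduction modulo $2\pi i$. In particular,
$|\Lambda(s)|\le Ce^{q\re s}$. Since $\sum_\alpha e^{-q\re\alpha}<\infty$, the
rounding of the multiplicities changes $\log|f(e^\zeta)|$ by at most
$e^{qx}$ times a constant depending on $\rho$. This accounts for the term $o(1)$.
It remains to estimate
\begin{equation} \label{3.24}
\sum_{p',j',\iota'}|\beta_{j',\iota'}|\,e^{-\rho\re s}\Lambda(s),\qquad
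s=\zeta-\alpha_{p',j',\iota'}.
\end{equation}
By our choice of $\zeta$,
\begin{equation} \label{3.25}
s=(p-p')+(z_j-z_{j'})+\pi i(\iota-\iota')+O(\ell/q).
\end{equation}

Suppose first that $(p',\iota')\ne(p,\iota)$. Then the distance from $s$ to
$2\pi i\Z$ is at least $1/8$, provided that $\rho$ is large. This follows from
(\ref{3.6}) if $\iota'=\iota$, and from $|\im(z_j-z_{j'})|\le1$ otherwise. Also,
$\re s=p-p'+O(1)$. By (\ref{3.11}) and (\ref{3.21}), these terms of (\ref{3.24})
contribute at most
$$ \frac{CQ}{q}\sum_{m\in\Z}\min\big(e^{-\gamma m},e^{(1-\gamma)m}\big)\le C\kappa. $$

Now let $(p',\iota')=(p,\iota)$, and write $\beta_{j'}$ for $\beta_{j',\iota}$.
In this case $1/q\le|s|\le2$ and $e^{-\gamma\re s}h(s)=1/s+O(1)$. It follows from
(\ref{3.11}) and (\ref{3.22}) that
$$ q|\beta_{j'}|e^{-\rho\re s}\Lambda(s)=\re\frac{e^{iqy}\beta_{j'}}{s}
+O\left(|\beta_{j'}|\Big(1+\frac1{q|s|^2}\Big)\right). $$
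For $j'=j$, the right hand side is $O(qw_j)$. For $j'\ne j$, we have
$|z_j-z_{j'}|\le C\ell|s|$, by (\ref{3.25}) and $|s|\ge1/q$. Using (\ref{3.25})
once more, we see that the right hand side equals
$$ \re\frac{e^{iqy}\beta_{j'}}{z_j-z_{j'}}
+O\left(|\beta_{j'}|\Big(1+\frac{\ell^2}{q|z_j-z_{j'}|^2}\Big)\right). $$
The main terms add up to $Q\re(e^{iqy}U_{j,\iota})$. As for the errors, we have
$\sum_{j'}|\beta_{j'}|\le CQ$, while (\ref{3.5}) and (\ref{3.7}) give
$$ \sum_{j'\ne j}\frac{|\beta_{j'}|}{|z_j-z_{j'}|^2}
\le\sum_{n=1}^J3Q\,4^n\big(w_j+C(J-n+1)\big)\le CQ^2w_j. $$
Division by $q$ completes the proof of (\ref{3.23}).

The admissible values of $y$ fill an interval of length $2\pi/q$. Hence we can
arrange that $e^{iqy}U_{j,\iota}=|U_{j,\iota}|$. Furthermore, (\ref{3.8}) implies
that
$$ \max(|U_{j,0}|,|U_{j,1}|)\ge c\big(\sqrt J+|S_j|\big)=c\sqrt J\,w_j. $$
We now fix $c_1$ in (\ref{3.20}) so small that the term $O(\kappa+\ell^2w_j)$ in
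(\ref{3.23}) is at most half of $(Q/q)\,c\sqrt J\,w_j$. This is possible because
$Q/q>1/8$, $w_j\ge1$ and $\ell^2/\sqrt J\to0$ as $J\to\infty$. Since $l$ was
arbitrary, we obtain for all large $v$ that
\begin{equation} \label{3.26}
\log M(e^x,f)\ge c\sqrt J\,W_v\,e^{\rho x},\qquad W_v:=\max_{|l-v|\le\ell}w_l.
\end{equation}

Finally, let $e^x\le r\le e^{x+1/Q}$. Both $n(r)$ and $QN(r)$ are at most
$$ \sum_{l=0}^{v+1}(v+2-l)\big(w_le^{\rho l/Q}+2\big). $$
We use $w_l\le W_v$ for $l\ge v-\ell$, and $w_l\le4\sqrt J$ for the other
indices. Since $2\le\rho/Q\le16$ and $\sum_{m>\ell}(m+2)e^{-2m}\le Ce^{-\ell}=C/J$,
the above sum is at most $CW_ve^{\rho x}$ for large $v$. As $M(r,f)\ge M(e^x,f)$,
we conclude from (\ref{3.26}) that
\begin{equation} \label{3.27}
\liminf_{r\to\infty}\frac{\log M(r,f)}{n(r)}\ge c\sqrt{\log\rho},\qquad
\liminf_{r\to\infty}\frac{\log M(r,f)}{N(r)}\ge c\rho\sqrt{\log\rho}.
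\end{equation}
The first inequality is the lower bound in (\ref{2.1}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
We have $K_\rho\ge\max(\kappa,a\sqrt{\log\rho})$ by (\ref{1.2}) and (\ref{2.1}).
The reverse estimate follows from (\ref{2.1}), because
$\sqrt{1+\log\rho}\le\kappa+\sqrt{\log\rho}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
For $\eta>0$, let $f$ be the canonical product with zeros $k^{(1+i\eta)/\rho}$,
$k=1,2,\ldots$. Then $n(r)=[r^\rho]$, and $f$ has order $\rho$. Fix
$t\in(0,2\pi)$, and consider the line $\Gamma$ given by
$\sigma(s)=(1+i\eta)s+it$, $s\in\R$. It avoids the poles of $h$, and
$|h(\sigma(s))|/\min(1,e^s)$ is bounded. Applying (\ref{3.1}) to each factor, we
obtain
$$ \log|f(e^{\sigma(x)})|=\re\int_\R n(e^{x-s})\,e^{q\sigma(s)}h(\sigma(s))\,
\sigma'(s)\,ds. $$
Put $\lambda:=\rho/(1+i\eta)$, so that $\rho s=\lambda(\sigma(s)-it)$. By the
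dominated convergence theorem,
$$ \lim_{x\to\infty}e^{-\rho x}\log|f(e^{\sigma(x)})|=\re\big(e^{i\lambda t}I\big),
\qquad I:=\int_\Gamma e^{(q-\lambda)\sigma}h(\sigma)\,d\sigma. $$
The shift of $\Gamma$ by $2\pi i$ multiplies $I$ by $e^{-2\pi i\lambda}$. It
crosses only the pole $2\pi i$, where the residue is $e^{-2\pi i\lambda}$. Hence
$I=\pi e^{-i\pi\lambda}/\sin\pi\lambda$. Since $|e^{\sigma(x)}|=e^x$, we have with
$\tau:=t-\pi$ that
\begin{equation} \label{3.28}
\liminf_{r\to\infty}\frac{\log M(r,f)}{n(r)}\ge
\pi\re\frac{e^{i\lambda\tau}}{\sin\pi\lambda}.
\end{equation}
Take $\tau=\pi/\rho$ if $\sin\pi\rho<0$. If $\sin\pi\rho>0$, then $\rho>2$, and we
take $\tau=2\pi/\rho$. In both cases $0<\tau<\pi$, and $e^{i\rho\tau}$ is the sign
of $\sin\pi\rho$. As $\lambda=\rho-i\rho\eta+o(\eta)$ for $\eta\to0$, the right
hand side of (\ref{3.28}) equals
$$ \kappa\re\big(1-i\rho\eta\,(i\tau-\pi\cot\pi\rho)\big)+o(\eta)
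=\kappa(1+\rho\tau\eta)+o(\eta). $$
This exceeds $\kappa$ for small $\eta>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
The function in the preceding proof has $N(r)\sim n(r)/\rho$, so that
$K_\rho^*\ge\rho\kappa$. If (\ref{3.20}) holds, then also
$K_\rho^*\ge c\rho\sqrt{\log\rho}$ by (\ref{3.27}). These two bounds give the lower
estimate in (\ref{2.3}).

For the upper estimate, we return to the first part of the proof of Theorem
\ref{thm1}, and put $g^*(x):=e^{-\rho x}N(e^x)$. Then $g^*=e_\rho*g$, so that
$\|g^*\|<\infty$. The inequality $n(e^x)\le\rho N(e^{x+\delta})$ gives
$g(x)\le e\rho\,g^*(x+\delta)$, whence $\|g\|\le e^2\rho\|g^*\|$. In particular,
(\ref{3.18}) holds for $g^*$ too. If $\log M(r,f)\ge KN(r)$ for all large $r$,
then the argument leading to (\ref{3.19}) shows that
$$ K\|g^*\|\le e^2\rho B_\epsilon\|g^*\|+O(e^{-\epsilon x_0}), $$
with the implied constant independent of $x_0$. Thus $K\le e^2\rho B_\epsilon$,
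and we obtain (\ref{2.3}) by letting $\epsilon\to0$.
\end{proof}

\end{document}
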